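\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newcommand{\A}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\od}{m_{\mathrm{od}}}
\newcommand{\ev}{m_{\mathrm{ev}}}

\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\modd}{mod}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
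\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem*{Remarks}{Remarks}

\begin{document}

\title{The dimension of the commuting variety of a nilpotent radical}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Let $\fu$ be the Lie algebra of the unipotent radical of a Borel subgroup $B$ of a reductive group in good characteristic. We express the dimension of the commuting variety of $\fu$, and the modality of $B$ on $\fu$, in terms of the exponents of the Weyl group. For $\GL_n$ we also find the components of maximal dimension. This proves Lim's conjecture on the class number of the unitriangular group $U_n(q)$. We further show that this class number is $q^{n^2/12+O(n^{3/2})}$ uniformly in $q$, so that the exponent in Higman's lower bound is the true one. \end{abstract}

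\maketitle

\section*{Introduction}
The subject of this paper is the commuting variety
\[ \cC_2(\fu):=\{(x,y)\in\fu\times\fu \ ; \ [x,y]=0\}.\]
Here $\fu$ is the Lie algebra of the unipotent radical of a Borel subgroup $B$ of a connected reductive group $G$ over an algebraically closed field $k$. Extending work of Goodwin--R\"ohrle \cite{GR}, Farnsteiner \cite{Fa} proved that
\begin{equation}\tag{$\ast$} \dim\cC_2(\fu)=\dim B-\dim Z(G)+\modd(B;\fu)\end{equation}
whenever $\Char(k)$ is good for $G$, and that $\cC_2(\fu)$ is then equidimensional precisely when $\modd(B;\fu)=0$. The last term is the modality
\[ \modd(B;\fu):=\max_i\,(\dim\{x\in\fu \ ; \ \dim B.x=i\}-i).\]
Formula ($\ast$) relates two numbers, neither of which was known in general. R\"ohrle \cite{Ro} gave lower bounds for the modality. Its value has been found by computer for simple groups of rank at most $8$ \cite{JR,GMR1,GMR2} and in type $A_r$ for $r\le15$ \cite{PS}. Our main result determines both numbers.

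\begin{thmA} Let $\Char(k)$ be good for $G$, and let $e_1,\ldots,e_r$ be the exponents of the root system of $G$. Then
\[ \dim\cC_2(\fu)=\sum_{i=1}^r\Big(2e_i-\Big\lfloor\frac{e_i}{2}\Big\rfloor-\Big\lfloor\frac{e_i}{3}\Big\rfloor\Big),\qquad
\modd(B;\fu)=\sum_{i=1}^r\Big(e_i-1-\Big\lfloor\frac{e_i}{2}\Big\rfloor-\Big\lfloor\frac{e_i}{3}\Big\rfloor\Big).\]
In particular, the modality is $\lfloor (r^2-4r+7)/12\rfloor$ in type $A_r$, it is $\lfloor r(r-1)/6\rfloor$ in types $B_r$ and $C_r$, and it is $\lfloor r(r-2)/6\rfloor$ in type $D_r$. \end{thmA}

\noindent
The new content is the upper bound for the four classical series. For the five exceptional types we quote the values recorded in \cite{GMR2}. For $r\ge2$, Theorem A also gives the dimension of the variety $\A(2,\fu)$ of two-dimensional abelian subalgebras, which is $\dim\cC_2(\fu)-4$ by \cite{Fa}.

In type $A$ we can say which components have the largest dimension.

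\begin{thmB} Let $G=\GL_n(k)$, with $\Char(k)$ arbitrary. Then $\dim\cC_2(\fu)=\lfloor 7n^2/12\rfloor$. For $n\ge8$, exactly $n/\gcd(n,6)$ irreducible components have this dimension. Each of them projects onto the nilradical of a parabolic subalgebra with at most five blocks. \end{thmB}

These questions are closely tied to the number $\kk(U_n(q))$ of conjugacy classes of the group of unitriangular $(n\times n)$-matrices over $\FF_q$. Higman \cite{Hi} showed that $\log_q\kk(U_n(q))$ lies asymptotically between $n^2/12$ and $n^2/4$, and asked for its true growth. The constant in the upper bound was lowered to $1/6$ by Vera-L\'opez and Arregi and to $7/44$ by Soffer, see \cite{So}. Put $\nu(n):=\lfloor n(n+6)/12\rfloor$. Lim \cite[Conj.~1.5]{Li} recently conjectured that $\kk(U_n(q))\sim K_nq^{\nu(n)}$ as $q\to\infty$, where $K_7=8$ and $K_n=n/\gcd(n,6)$ otherwise. He proved the corresponding lower bound and checked the conjecture for $n\le16$. Our third result answers Higman's question for every $q$ and proves Lim's conjecture.

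\begin{thmC} \begin{enumerate}
\item For every $n\ge1$ and every prime power $q$,
\[ q^{\nu(n)}\le\kk(U_n(q))\le 2\,n!\;q^{n(n+6)/12+2n^{3/2}}.\]
\item For fixed $n\ge8$ we have $\kk(U_n(q))=\frac{n}{\gcd(n,6)}\,q^{\nu(n)}+O(q^{\nu(n)-1/2})$.
\end{enumerate}\end{thmC}

Like Soffer, we sort the pairs $(x,y)$ by the Jordan type of $x$ and bound the centralizer $C_\fu(x)$. The action of $\GL_2(k)$ on commuting pairs, used in \cite{Pr,GR,Fa}, shows that at a general point of a component this centralizer lies in the closure of the orbit $G.x$. The main step is a bound for the dimension of linear subspaces of $C_\fg(x)\cap\overline{G.x}$, where $\fg:=\Lie(G)$. It is related to McNinch's theorem \cite{McN} that, under a restriction on $\Char(k)$, commuting nilpotent elements lie in the nilpotent radical of the centralizer of their generic linear combination. We obtain it by moving the subspace to a fixed point in the Grassmannian, a device used for spaces of nilpotent elements in \cite{DKK}.

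After some preparation in Section \ref{S:Pre}, this bound is proved in Section \ref{S:Sub}. Theorems A, B and C occupy Sections \ref{S:Dim}, \ref{S:Top} and \ref{S:Fin}.

\section{Preliminaries}\label{S:Pre}
Except in Section \ref{S:A}, the group $G$ is $\GL(V)$, $\Sp(V)$ or $\SO(V)$, where $\dim V=n$. In the last two cases $\Char(k)\ne2$, and in the last case $n\ge3$. There are finitely many nilpotent orbits in $\fg$, and such an orbit $\cO=G.x$ satisfies
\begin{equation}\label{half} \dim\cO=\dim\fg-\dim C_\fg(x),\qquad \dim(\cO\cap\fu)=\tfrac12\dim\cO,\end{equation}
see \cite[\S2, \S10]{Ja}. Let $\pr_1:\cC_2(\fu)\to\fu$ be the first projection. Our first lemma is a variant of \cite[(1.3)]{Fa}.

\begin{Lemma}\label{comp} Let $Z$ be an irreducible component of $\cC_2(\fu)$. Then $X:=\pr_1(Z)$ is closed and $B$-stable. There are a nilpotent orbit $\cO$ and a dense open $B$-stable subset $X^\circ$ of $X$, contained in $\cO$, such that
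\begin{enumerate}
\item $Z=\overline{\pr_1^{-1}(X^\circ)}$, so that $X$ determines $Z$;
\item $\dim X\le\frac12\dim\cO$;
\item $\dim Z=\dim X+\dim C_\fu(x)$ and $C_\fu(x)\subseteq X\subseteq\overline{\cO}$ for all $x\in X^\circ$.
\end{enumerate}\end{Lemma}

\begin{proof} The connected group $B\times\GL_2(k)$ acts on $\cC_2(\fu)$, the second factor by linear substitutions in $(x,y)$, and so it stabilizes $Z$. Hence $X=\{x \ ; \ (x,0)\in Z\}$ is closed and $B$-stable, and $X$ is also the second projection of $Z$. Since $X$ is irreducible, some orbit $\cO$ meets it in a dense open subset. Let $X^\circ$ be the set of points of $X\cap\cO$ at which $\dim C_\fu(x)$ is minimal. Then $\pr_1^{-1}(X^\circ)$ is a vector bundle over $X^\circ$. It is irreducible and contains a dense subset of $Z$. This gives (1) and (3), and (2) follows from \eqref{half}. \end{proof}

Let $\lambda$ be a partition of $n$ with parts $\ell_1,\ldots,\ell_m$, listed in any order, and let $m_\ell$ be the number of parts equal to $\ell$. We put
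\[ \Psi(\lambda):=\sum_{\ell\ge1}(m_\ell^2+m_\ell m_{\ell+1}),\qquad \Xi(\lambda):=\frac12\sum_{i,j=1}^m\min(\ell_i,\ell_j)-\frac1{12}\Big(\sum_{i=1}^m\ell_i\Big)^2,\]
\[ a:=m_1-m_5,\qquad b:=m_2-m_4,\qquad c:=m_1-m_3+m_5.\]
Let $\bar\lambda$ be obtained from $\lambda$ by deleting all parts $\ge6$.

\begin{Lemma}\label{quad} \begin{enumerate}
\item $\Xi(\lambda)\le\Xi(\bar\lambda)$. If $\lambda\ne\bar\lambda$, then $\Psi(\lambda)\ge\Psi(\bar\lambda)+1$.
\item $12(\Psi(\bar\lambda)-\Xi(\bar\lambda))=4(a^2+ab+b^2)+3c^2$.
\end{enumerate}\end{Lemma}

\begin{proof} We have $12\,\Xi(\lambda)=\sum_{i,j}\min(\ell_i,\ell_j)(6-\max(\ell_i,\ell_j))$, and (1) follows. The same formula shows that both sides of (2) are equal to
\[ 7m_1^2+4m_2^2+3m_3^2+4m_4^2+7m_5^2-6m_3(m_1+m_5)-2m_1m_5-8m_2m_4+4(m_1-m_5)(m_2-m_4).\qedhere\]
\end{proof}

\section{Subspaces of centralizers}\label{S:Sub}
\subsection{Jordan blocks}
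Fix a nilpotent element $x\in\fg$ of Jordan type $\lambda$, and put $\fc:=C_\fg(x)$. We recall the structure of $\fc$ from \cite[\S1, \S3]{Ja}.

Write $V=\bigoplus_{i=1}^mV_i$, where the block $V_i=k[x]v_i$ has dimension $\ell_i$. Let $M_\ell$ be the span of the $v_i$ with $\ell_i=\ell$. We grade $V$ by giving $x^sv_i$ the degree $2s+1-\ell_i$. Let $\xi_{ij}$ be the $k[x]$-linear map that sends $v_j$ to $x^{\max(\ell_i-\ell_j,0)}v_i$ and kills the other blocks. The maps $x^s\xi_{ij}$ with $0\le s<\min(\ell_i,\ell_j)$ form a basis of $\End_{k[x]}(V)$, and $x^s\xi_{ij}$ has degree $2s+|\ell_i-\ell_j|$.

For $\Sp(V)$ and $\SO(V)$, the blocks can be chosen so that $V_i$ is dual to $V_{i'}$ and orthogonal to all other blocks, where $i\mapsto i'$ is an involution fixing at most one block of each size. The space $M_\ell$ carries the nondegenerate form $(v,x^{\ell-1}w)$. This form is alternating if $\ell$ is odd and $G=\Sp(V)$, or if $\ell$ is even and $G=\SO(V)$. We then call $\ell$ \emph{alternating}; no block of such a size is self-dual. For the other $\ell$ the form is symmetric.

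In all cases the grading comes from a cocharacter $\tau$ of $G$. We have $x\in\fg_2$ and $\fc=\bigoplus_{j\ge0}\fc_j$. Moreover, $\fc_0$ is the Lie algebra of the product of the groups $\GL(M_\ell)$, respectively of the groups $\Sp(M_\ell)$ and $\SO(M_\ell)$. Let $S$ be the diagonal maximal torus of this product. It acts on $V_i$ by a character $\epsilon_i$, and $\epsilon_{i'}=-\epsilon_i$ in the presence of a form. For $\GL(V)$ we have
\begin{equation}\label{glc} \dim\fc=\sum_{i,j}\min(\ell_i,\ell_j),\qquad \dim\fc_0+\tfrac12\dim\fc_1=\Psi(\lambda).\end{equation}

We call a linear subspace $W\subseteq\fc$ \emph{admissible} if $x\in W\subseteq\overline{G.x}$.

\begin{Lemma}\label{loc} Let $W$ be admissible and let $V'$ be a sum of blocks. If $y\in W$ stabilizes $V'$ and kills the other blocks, then
\[ \rk\,(\alpha x+y)^j|_{V'}\le\rk\, x^j|_{V'}\qquad\text{for all }\alpha\in k,\ j\ge1.\]
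In particular, $\dim\ker(y|_{V'})$ is at least the number of blocks in $V'$. \end{Lemma}

\begin{proof} We have $\rk(\alpha x+y)^j\le\rk x^j$ on $V$. For $\alpha\ne0$, the other blocks contribute equally to both sides. The case $\alpha=0$ follows by semicontinuity. \end{proof}

\subsection{A bound for the codimension}
We put $\rho(\lambda):=0$ for $G=\GL(V)$. Otherwise we put $\rho(\lambda):=\frac12\sum m_\ell$, the sum being taken over all alternating $\ell\ge2$.

\begin{Proposition}\label{codim} Every admissible subspace $W$ satisfies
\[ \codim_\fc W\ge\dim\fc_0+\tfrac12\dim\fc_1-\rho(\lambda).\]
\end{Proposition}

\begin{proof} The admissible subspaces of a given dimension form a closed subset of a Grassmannian, stable under the torus $S\cdot\tau(k^\times)$. By Borel's fixed point theorem we may assume that $W$ is graded and $S$-stable. We can then count the codimension one weight at a time.

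\smallskip
(a) \emph{The even degrees contribute at least $\dim\fc_0$.}

Since $W$ consists of nilpotent elements, $W\cap\Lie(S)=0$, and the weight $0$ contributes at least $\dim S$. Let $y_+,y_-\in\fc_0$ be root vectors for opposite roots $\pm\beta$, acting on $M_\ell$, say. We show that the weights $\pm\beta$ contribute at least $2$. This is clear if neither vector lies in $W$, so assume that $y_+\in W$. As $y_++y_-$ is not nilpotent, $y_-\notin W$. It remains to find a vector of weight $-\beta$ and positive even degree outside $W$.

For $\GL(V)$ we may take $y_+=\xi_{ij}$ and $y_-=\xi_{ji}$. The map $y_++xy_-$ sends $v_j\mapsto v_i\mapsto xv_j$, so its kernel on $V_i\oplus V_j$ is a line. Lemma \ref{loc} gives $xy_-\notin W$.

In the other two cases $y_\pm$ generate a copy of $\mathfrak{sl}_2$, and $M_\ell$ is a sum of its irreducible modules of dimension at most $3$. Since $\Char(k)\ne2$, we can scale $y_-$ so that $(y_++ty_-)^3=t(y_++ty_-)$ for an indeterminate $t$. Then $y:=y_++x^2y_-$ belongs to $\fc$ and satisfies $y^3=x^2y$. On $V':=k[x]M_\ell$ we have $x^\ell=0$, whereas
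\[ (x+y)^\ell-(x-y)^\ell=2\sum_{j\text{ odd}}\binom{\ell}{j}x^{\ell-1}y=2^\ell x^{\ell-1}y_+\ne0.\]
Lemma \ref{loc} gives $y\notin W$, and hence $x^2y_-\notin W$.

\smallskip
(b) \emph{Degree $1$ contributes at least $\frac12\dim\fc_1-\rho(\lambda)$.}

For $\GL(V)$, the weight spaces of $\fc_1$ are the lines $k\xi_{ij}$ with $|\ell_i-\ell_j|=1$. Of the two maps $\xi_{ij}:V_j\to V_i$ and $\xi_{ji}:V_i\to V_j$, one is injective and the other has a one-dimensional kernel. Thus $\xi_{ij}+\xi_{ji}\notin W$ by Lemma \ref{loc}, and (b) follows.

In the other cases, $\fc_1$ has the basis $\zeta_{ij}:=\xi_{ij}-\xi_{ij}^*$, where $\ell_i$ is alternating and $|\ell_i-\ell_j|=1$. The adjoint $\xi_{ij}^*$ is a nonzero multiple of $\xi_{j'i'}$, and $\zeta_{ij}$ has weight $\epsilon_i-\epsilon_j$. If $j\ne j'$, then $\zeta_{ij}$ and $\zeta_{i'j'}$ span opposite weight spaces. Their sum involves four blocks and has a two-dimensional kernel on these. Hence at most one of them lies in $W$.

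There remain the weights $\pm\epsilon_i$, one pair for each set $\{i,i'\}$ with $\ell_i$ alternating. They have multiplicity $d$, where $d\le2$ is the number of self-dual blocks of size $\ell_i\pm1$. We need a contribution of $d-1$ if $\ell_i\ge2$, and of $d$ if $\ell_i=1$. Suppose that $d=2$, and let $V_j,V_l$ be the two self-dual blocks. Then $\zeta_{ij}+\zeta_{i'l}$ maps
\[ V_{i'}\to V_j\to V_i\to V_l\to V_{i'}\]
and has a two-dimensional kernel on these four blocks. So it is not in $W$. Finally, suppose that $\ell_i=1$ and $d\ne0$. Then $d=1$, and the self-dual block $V_j$ has size $2$. On $V_i\oplus V_{i'}\oplus V_j$ the maps $\zeta_{ij}$ and $\zeta_{i'j}$ have rank $2$, while $x$ has rank $1$. So neither lies in $W$. \end{proof}

\subsection{The case of equality}
The next result is only needed in Section \ref{S:Top}. Let $G=\GL(V)$. An element $y\in\fc_1$ is given by linear maps $\phi_\ell:M_\ell\to M_{\ell+1}$ and $\psi_\ell:M_{\ell+1}\to M_\ell$, where $yv=x\phi_\ell v+\psi_{\ell-1}v$ for $v\in M_\ell$.

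\begin{Proposition}\label{equal} Let $G=\GL(V)$, and let $W$ be admissible of codimension $\Psi(\lambda)$ in $\fc$. Then $W=\fc_{\ge2}\oplus\bigoplus_\ell N_\ell$, where each $N_\ell\subseteq\fc_1$ is either $\Hom(M_\ell,M_{\ell+1})$ or $\Hom(M_{\ell+1},M_\ell)$. \end{Proposition}

\begin{proof} Let $W'$ be an $S$-fixed point in the closure of the $S$-orbit of $\lim_{t\to0}\tau(t).W$. Then $W'$ is admissible and graded, and $\dim W'_{\ge j}=\dim(W\cap\fc_{\ge j})$ for all $j$. All estimates in the preceding proof must be equalities for $W'$. The weight $0$ shows that $x\xi_{jj}\in W'$ for every $j$. If $i\ne j$ and $\ell_i=\ell_j=\ell$, then $(x\xi_{jj}+\xi_{ij})^\ell v_j=x^{\ell-1}v_i\ne0$, so $\xi_{ij}\notin W'$ by Lemma \ref{loc}. Hence $W'_0=0$, $\dim W_1'=\frac12\dim\fc_1$ and $\fc_{\ge2}\subseteq W'$. It follows that $W=W_1\oplus\fc_{\ge2}$, where $W_1\subseteq\fc_1$ has half the dimension of $\fc_1$.

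We claim that every $y\in W_1$ satisfies
\begin{equation}\label{zero} \psi_\ell\phi_\ell=0\quad\text{and}\quad\phi_\ell\psi_\ell=0\qquad\text{for all }\ell.\end{equation}
Choose scalars $s_j\in k^\times$, and let $z\in\fc_2$ act on the blocks of size $j$ as $s_jx$. Write $(z+ty)^\ell=\sum_jt^jQ_j$. Its rank is at most $\rk x^\ell=\rk Q_0$ for all $t\in k$. So every $v\in M_\ell\subseteq\ker Q_0$ extends to an element $v+tv'+t^2v''+\cdots$ of its kernel over $k[[t]]$. Let $H_d$ be the complete symmetric polynomial of degree $d$, with $H_{-1}=0$. The equation $Q_0v'+Q_1v=0$ gives
\[ v'\equiv-s_{\ell+1}^{-\ell}H_{\ell-1}(s_\ell,s_{\ell+1})\,\phi_\ell v\pmod{\ker x^\ell}.\]
Now project the equation $Q_0v''+Q_1v'+Q_2v=0$ to the blocks of size $\ell$. This projection kills $Q_0V$ and $Q_1(\ker x^\ell)$, and we obtain
\[ \big(H_{\ell-2}(s_\ell,s_\ell,s_{\ell+1})-s_{\ell+1}^{-\ell}H_{\ell-1}(s_\ell,s_{\ell+1})^2\big)\psi_\ell\phi_\ell+H_{\ell-2}(s_\ell,s_\ell,s_{\ell-1})\,\phi_{\ell-1}\psi_{\ell-1}=0.\]
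This is an identity of Laurent polynomials in the $s_j$. The coefficient of $s_{\ell+1}^{-\ell}$ yields $\psi_\ell\phi_\ell=0$. For $\ell\ge2$, the coefficient of $s_{\ell-1}^{\ell-2}$ then yields $\phi_{\ell-1}\psi_{\ell-1}=0$. This proves \eqref{zero}.

The quadratic form $\sum_\ell\tr(\psi_\ell\phi_\ell)$ on $\fc_1$ has a nondegenerate polarization and vanishes on $W_1$. Thus $W_1=W_1^\perp$. Let $y\in W_1$, $g\in\End(M_\ell)$ and $g'\in\End(M_{\ell+1})$. Consider the two elements of $\fc_1$ whose only components are $(\phi_\ell g,g\psi_\ell)$ and $(g'\phi_\ell,\psi_\ell g')$, respectively. By the polarized form of \eqref{zero}, they are orthogonal to $W_1$ and so lie in $W_1$. Taking diagonal matrix units for $g$ and $g'$, we see that $W_1$ is the sum of its intersections with the planes $k\xi_{ij}\oplus k\xi_{ji}$. By \eqref{zero} and the value of $\dim W_1$, each intersection is $k\xi_{ij}$ or $k\xi_{ji}$. Arbitrary $g$ and $g'$ show that the choice depends only on $\ell_i$ and $\ell_j$. \end{proof}

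\section{The dimension formula}\label{S:Dim}
\subsection{Classical groups}
For a Lie algebra $\fn$ we put $D(\fn):=2\dim\fn-\dim[\fn,\fn]$. Since $\cC_2(\fn)$ is defined by $\dim[\fn,\fn]$ equations, each of its components has dimension at least $D(\fn)$. The lower bound below rests on this count, which is of the kind used in \cite{Hi,Ro}.

\begin{Proposition}\label{class} Let $\Delta$ be $7n^2/12$, $(7n^2+10n)/24$ or $(7n^2-4n)/24$, according as $G$ is $\GL(V)$, $\Sp(V)$ or $\SO(V)$. Then $\dim\cC_2(\fu)=\lfloor\Delta\rfloor$, and this number equals $D(\fn)$ for the nilradical $\fn\subseteq\fu$ of some parabolic subalgebra. \end{Proposition}

\begin{proof} For a nilpotent element of type $\lambda$ with orbit $\cO$, we put
\[ \delta(\lambda):=\tfrac12\dim\cO+\dim\fc-\dim\fc_0-\tfrac12\dim\fc_1.\]
Let $Z$ be a component of $\cC_2(\fu)$. In the notation of Lemma \ref{comp}, $C_\fu(x)$ is admissible for $x\in X^\circ$. If $\lambda$ is the type of $x$, then Proposition \ref{codim} gives
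\begin{equation}\label{upper} \dim Z\le\delta(\lambda)+\rho(\lambda).\end{equation}
We show that the right-hand side is at most $\Delta$. Put $R:=12(\Psi(\lambda)-\Xi(\lambda))$. Since $a$ and $b$ are integers, Lemma \ref{quad} implies $R\ge4(a^2+ab+b^2)\ge4\max(|a|,|b|)$. For $\GL(V)$, \eqref{half} and \eqref{glc} give
\begin{equation}\label{dA} 12\,\delta(\lambda)=12\Delta-R\le12\Delta.\end{equation}

Let $\varepsilon:=1$ for $\Sp(V)$ and $\varepsilon:=-1$ for $\SO(V)$. Let $\od$ and $\ev$ be the numbers of odd and even parts of $\lambda$. Then
\begin{align*} 2\dim\fg&=n^2+\varepsilon n, & 2\dim\fc&=\textstyle\sum_{i,j}\min(\ell_i,\ell_j)+\varepsilon\od,\\
\dim\fc_1&=\textstyle\sum_\ell m_\ell m_{\ell+1}, & 2\dim\fc_0&=\textstyle\sum_\ell m_\ell^2+\varepsilon(\od-\ev),\end{align*}
and therefore $24\,\delta(\lambda)=7n^2+6\varepsilon(n+2\ev-\od)-R$.

For $\Sp(V)$ we have $2\rho(\lambda)=\od-m_1$. Comparing the coefficients of each $m_\ell$ shows that $12\ev+6\od-12m_1\le4n+4b$. Hence
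\begin{equation}\label{dC} 24(\delta(\lambda)+\rho(\lambda))\le24\Delta+4b-R\le24\Delta,\end{equation}
and the first inequality is an equality if all parts are $2$ or $4$. For $\SO(V)$ we have $2\rho(\lambda)=\ev$ and $6\od\le2n+4a$. Hence
\begin{equation}\label{dB} 24(\delta(\lambda)+\rho(\lambda))\le24\Delta+4a-R\le24\Delta,\end{equation}
and the first inequality is an equality if all parts are $1$, $3$ or $5$. We have shown that $\dim\cC_2(\fu)\le\Delta$.

For the lower bound, suppose that all parts of $\lambda$ have the same parity. Then the grading of $\fg$ is even, and after conjugation the nilradical $\fn:=\fg_{\ge2}$ lies in $\fu$. Since $\fc\subseteq\fg_{\ge0}$ and the trace form is nondegenerate, $[x,\fg_j]=\fg_{j+2}$ for $j\ge0$. Thus $\dim\fn=\frac12\dim\cO$ and $\dim\fc_{\ge2}=\dim\fn-\dim[\fn,\fn]$, so that
\[ \delta(\lambda)=D(\fn)\le\dim\cC_2(\fu).\]
It suffices to find such a $\lambda$ with $\delta(\lambda)>\Delta-1$. We use two families.
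\begin{enumerate}
\item[(i)] For even $n$, write $n=6j+2b$ with $|b|\le1$, and take $\lambda=(4^j,2^{j+b})$. Here $R=4b^2$.
\item[(ii)] For $n\ne2$, write $n=12j+4a-3c$ with $|a|\le1$ and $-2\le c\le1$, and take $\lambda=(5^j,3^{2j+a-c},1^{j+a})$. Here $R=4a^2+3c^2$.
\end{enumerate}
The multiplicities are non-negative; in (ii), the case $j=0$, $a=-1$ would force $n=2$. For $\GL(V)$ we use (i) if $n$ is even, and (ii), with $c=\pm1$, if $n$ is odd. Then \eqref{dA} gives $\Delta-\delta(\lambda)\le7/12$. For $\Sp(V)$ we use (i), and \eqref{dC} gives $\Delta-\delta(\lambda)\le8/24$. For $\SO(V)$ we use (ii), and \eqref{dB} gives $\Delta-\delta(\lambda)\le20/24$. In the last two cases $\lambda$ has no alternating parts, so it is the type of an element of $\fg$ and $\rho(\lambda)=0$. \end{proof}

\subsection{Proof of Theorem A}\label{S:A}
\begin{proof} Put $\sigma(e):=e-1-\lfloor e/2\rfloor-\lfloor e/3\rfloor$. Since $\dim B-\dim Z(G)=\sum_i(e_i+1)$, the two formulas of Theorem A are equivalent by ($\ast$). The Lie algebra $\fu$ depends only on $k$ and the root system, and it is the direct sum of the corresponding algebras of the irreducible components. So we may assume that the root system is irreducible.

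In the classical types, ($\ast$) and Proposition \ref{class} give the values of $\modd(B;\fu)$ listed at the end of Theorem A. We compare them with $\sum_i\sigma(e_i)$. The values $\sigma(1),\ldots,\sigma(6)$ are $0,0,0,0,1,0$, and $\sigma(e+6)=\sigma(e)+1$. When $r$ is replaced by $r+6$, both expressions grow by $r+1$ in type $A_r$, by $2r+5$ in types $B_r$ and $C_r$, and by $2r+4$ in type $D_r$. They also agree for six consecutive ranks, where both take the values
\[ A_1\text{--}A_6:\ 0,0,0,0,1,1;\qquad B_2\text{--}B_7:\ 0,1,2,3,5,7;\qquad D_4\text{--}D_9:\ 1,2,4,5,8,10.\]

In types $G_2,F_4,E_6,E_7,E_8$ and good characteristic, the modality is $1,4,5,10,20$, respectively \cite{GMR2}. These are again the values of $\sum_i\sigma(e_i)$. \end{proof}

\begin{Remarks} (1) The hypothesis on $\Char(k)$ cannot be omitted. For $B_2$ in characteristic $2$, the algebra $[\fu,\fu]$ is one-dimensional, so $\dim\cC_2(\fu)=7$ rather than $6$.

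(2) The number $\sigma(e)$ is the dimension of the space of cusp forms of weight $2e+2$ for $\SL_2(\ZZ)$. Our proof does not explain this coincidence. \end{Remarks}

\section{Components of maximal dimension}\label{S:Top}
In this section $G=\GL_n(k)$ with $n\ge8$, and $\fu$ consists of the strictly upper triangular matrices. For a composition $h=(h_1,\ldots,h_L)$ of $n$, let $\fn_h\subseteq\fu$ be the nilradical of the parabolic subalgebra with diagonal blocks of these sizes. Then
\begin{equation}\label{Dh} D(\fn_h)=\tfrac12n^2+\sum_sh_sh_{s+1}-\tfrac12\sum_sh_s^2.\end{equation}
By Proposition \ref{class}, this is at most $\lfloor7n^2/12\rfloor$. We call $h$ \emph{optimal} if equality holds. The gradings in the following proof are those attached to pyramids in \cite{EK}.

\begin{Proposition}\label{top} The map $Z\mapsto\pr_1(Z)$ is a bijection from the set of components of $\cC_2(\fu)$ of maximal dimension onto the set of $\fn_h$ with $h$ optimal. An optimal composition has at most five parts. \end{Proposition}

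\begin{proof} The map is injective by Lemma \ref{comp}. If $h$ is optimal, then a component of $\cC_2(\fn_h)$ containing $\fn_h\times\{0\}$ is a component of $\cC_2(\fu)$ of maximal dimension, with projection $\fn_h$.

Conversely, let $Z$ have maximal dimension, take $X,X^\circ,\cO$ from Lemma \ref{comp}, and let $\lambda$ be the type of $\cO$. As $\delta(\lambda)$ is an integer, \eqref{upper} and \eqref{dA} give $\dim Z=\delta(\lambda)$ and $\Psi(\lambda)-\Xi(\lambda)<1$. Consequently $\dim X=\frac12\dim\cO$, and Proposition \ref{equal} applies to $C_\fu(x)$ for all $x\in X^\circ$. The pairs $(x,C_\fu(x))$ thus fall into finitely many $G$-orbits. Shrinking $X^\circ$, and keeping it $B$-stable, we may assume that they are all conjugate, and that $X$ is the only component of $\overline{\cO\cap\fu}$ that meets $X^\circ$. Fix $x\in X^\circ$.

\smallskip
(a) \emph{The largest part $L$ of $\lambda$ is at most $5$, and successive part sizes differ by at most $2$.}

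Lemma \ref{quad} gives $\lambda=\bar\lambda$, $|c|\le1$ and $a^2+ab+b^2\le2$. If two successive sizes differ by $3$ or more, then $m_3=0$, so $m_1+m_5=c\le1$. Hence $\lambda$ is $(4^j,1)$ or $(5,2^j)$ with $j\ge1$. In both cases $j^2-j+1\le2$, so $j=1$ and $n\le7$, a contradiction.

\smallskip
(b) \emph{Construction of a parabolic subgroup.}

To each block $V_i$ we attach an interval $[\alpha_i,\omega_i]$ of $\ell_i$ integers, depending only on $\ell_i$. The size $L$ gets $[1,L]$. In passing from a size $\ell$ to the next smaller size $\ell'$, we remove both endpoints if $\ell'=\ell-2$. If $\ell'=\ell-1$, we remove the right endpoint if $\Hom(M_\ell,M_{\ell'})\subseteq C_\fu(x)$, and the left endpoint otherwise.

Give $x^sv_i$ the \emph{level} $\omega_i-s$, and let $h_s$ be the dimension of level $s$. Let $P$ be the group of automorphisms of $V$ that do not raise levels, with Lie algebra $\fp$ and nilradical $\fn$. The intervals are nested, so $\fc\subseteq\fp$ and $\dim\fc=\sum_sh_s^2=\dim\fp-\dim\fn$. Thus $C_G(x)\subseteq P$, $[\fp,x]=\fn$, and $P.x$ is open in $\fn$. Since $x$ lowers levels by exactly one, also $[\fn,x]=[\fn,\fn]$. The elements of $\fc_0$ preserve levels, as do the $\xi_{ij}\in\fc_1$ outside $C_\fu(x)$. Therefore $C_\fn(x)\subseteq C_\fu(x)$.

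After conjugation by $B$, we may assume that $P$ contains the diagonal torus. Put $\fa:=\fn\cap\fu$.

\smallskip
(c) \emph{We have $\fa\subseteq X$, and $C_\fn(z)\subseteq\fu$ for all $z\in\fa\cap P.x$.}

The set $\fa\cap P.x$ is open in $\fa$, contains $x$, and lies in $\cO\cap\fu$. This gives the first claim. If $z\in\fa\cap P.x\cap X^\circ$, then $(z,C_\fu(z))=g.(x,C_\fu(x))$ for some $g\in G$, and $g\in P$ because $C_G(x)\subseteq P$. Hence $C_\fn(z)\subseteq\fu$. This extends to all of $\fa\cap P.x$, over which the spaces $C_\fn(z)$ form a vector bundle.

\smallskip
(d) \emph{We have $\fn=\fn_h$.}

The filtration by levels is split by the standard basis $u_1,\ldots,u_n$, and from now on levels refer to this splitting. The two splittings are conjugate under the unipotent radical of $P$. Let $\fa(1)$ consist of the elements of $\fa$ that lower levels by exactly one. The component of $x$ in $\fa(1)$ then lies in $P.x$ and has a homogeneous Jordan basis with the intervals of (b). A general $z\in\fa(1)$ is conjugate to this component under the Levi subgroup, so it has the same properties. We now write $V_i$ for the blocks of such a $z$.

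Let $1\le s<L$. Suppose that $V_j$ meets level $s+1$, that $V_i$ meets level $s$, and that
\begin{equation}\label{adj} \alpha_j\le\alpha_i+1,\qquad\omega_j\le\omega_i+1.\end{equation}
Then there is a $k[z]$-linear map $V_j\to V_i$ that lowers levels by one and is nonzero on level $s+1$. By (c), its extension by zero lies in $\fu$. So if $u_\kappa$ has level $s+1$ and a nonzero component in $V_j$, and if $u_\iota$ has level $s$ and the coordinate function $u_\iota^*$ is nonzero on $V_i$, then $\iota<\kappa$.

Let $f_s$ and $l_s$ be the first and the last index of level $s$. For each $j$ as above, some $i$ satisfies \eqref{adj}: take $i=j$ if $\alpha_j\le s$, and otherwise a block with $\alpha_i=s$, which exists by the construction in (b). Hence $f_s<f_{s+1}$. In the same way each $i$ admits a $j$, so $l_s<l_{s+1}$. Thus $\fa(1)$ contains the sums of matrix units $\sum_sE_{f_s,f_{s+1}}$ and $\sum_sE_{l_s,l_{s+1}}$, and a general $z$ satisfies
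\[ z^su_{f_{s+1}}\ne0\qquad\text{and}\qquad u_{l_s}^*\circ z^{L-s}\ne0.\]
Therefore $u_{f_{s+1}}$ has a nonzero component in a block $V_j$ with $\alpha_j=1$, and $u^*_{l_s}$ is nonzero on a block $V_i$ with $\omega_i=L$. This pair satisfies \eqref{adj}. Hence $l_s<f_{s+1}$ for all $s$, which proves (d).

\smallskip
Now $\fn_h=\fa\subseteq X$, and both have dimension $\frac12\dim\cO$. So $X=\fn_h$. By Lemma \ref{comp}(3) we have $C_\fu(x)=C_\fn(x)$, and $[\fn,x]=[\fn,\fn]$ gives $\dim Z=D(\fn_h)$. Thus $h$ is optimal, and it has $L\le5$ parts. \end{proof}

\begin{proof}[Proof of Theorem B] In view of Propositions \ref{class} and \ref{top}, it remains to count the optimal compositions. Regard a function $h:\ZZ/6\cong\ZZ/2\times\ZZ/3\to\NN_0$ with sum $n$ as a $(2\times3)$-table with row sums $r_1,r_2$ and column sums $c_1,c_2,c_3$. With indices read modulo $6$, the right-hand side of \eqref{Dh} equals
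\[ r_1r_2+(c_1c_2+c_1c_3+c_2c_3)\le\lfloor n^2/4\rfloor+\lfloor n^2/3\rfloor=\lfloor7n^2/12\rfloor.\]
Equality holds exactly when the row sums differ by at most one and so do the column sums. Call such a table even.

An optimal composition, padded with zeros, is an even table with a zero entry. Conversely, rotate such a table so that $h_6=0$. Its support is an interval, since otherwise deleting the zeros would raise \eqref{Dh} above $\lfloor7n^2/12\rfloor$. So the even tables with a zero entry are the rotations of optimal compositions, six for each composition.

There are $6/\gcd(n,6)$ choices for the row and column sums of an even table. For each choice, the tables with a zero entry are the lattice points on the boundary of a polygon. Since $r_i\ge c_j$ for all $i,j$, the side on which the $(i,j)$-entry vanishes has lattice length $n-r_i-c_j\ge0$. These six lengths add up to $n$. Hence there are $6n/\gcd(n,6)$ even tables with a zero entry, and $n/\gcd(n,6)$ optimal compositions. \end{proof}

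\section{Unitriangular groups}\label{S:Fin}
We now work over $\FF_q$, and $\fu$ is the space of strictly upper triangular $(n\times n)$-matrices over this field. For $x\in\fu$ we keep the notation of Section \ref{S:Sub}, with $G=\GL(V)$. A general point of a component need not be rational, so we require a substitute. We call $x$ \emph{saturated} if
\[ \dim\ker y\ge\dim\ker x-\sqrt n\qquad\text{for all }y\in C_\fu(x).\]

\subsection{Centralizers of saturated elements}
Fix a numbering of the parts of $\lambda$. A symmetric $(m\times m)$-matrix with non-negative real entries is \emph{balanced} if, for some $r\le m$, it is supported on $\{1,\ldots,r\}^2$, its row sums are at most $1$, and its $i$-th row sum equals $1$ whenever $i\le r$ and $\ell_i\ge2$.

\begin{Lemma}\label{bal} For a suitable numbering of the parts of $\lambda$, there is a step function $\pi$ on $[0,m]$, with values in the balanced matrices, such that $\Pi:=\int_0^m\pi$ has entries in $\{0,1\}$ and
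\[ \sum_{i,j}\Pi_{ij}\big(1-\tfrac12|\ell_i-\ell_j|\big)\ge\Xi(\lambda).\]
\end{Lemma}

\begin{proof} Let $\chi_d$ be the indicator function of $[0,d)$. We construct a symmetric non-negative $\pi$ whose $i$-th row sum is at most $1$ if $\ell_i=1$, and is of the form $\chi_{d_i}$ with $d_i\le m$ if $\ell_i\ge2$. Its values become balanced when we list the parts $1$ first and the others by decreasing $d_i$. Parts $\ge6$ get $d_i=0$, so by Lemma \ref{quad}(1) we may assume that $\lambda=\bar\lambda$.

For sets $I,I'$ of sizes, let $J_{I,I'}$ be the symmetric matrix with entry $1$ at $(i,j)$ and $(j,i)$ whenever $\ell_i\in I$ and $\ell_j\in I'$, and with entry $0$ elsewhere. Write $J_I:=J_{I,I}$ and $\mu:=m_3+m_4$. Terms below whose matrix is zero are to be omitted.

Suppose first that $m_5\ge\mu$. With $d:=m_1+m_2+m_3$ and $d':=m_4+m_5$, we take
\[ \pi:=\frac{\chi_d}{d}J_{\{1,2,3\}}+\frac{\chi_{d'}}{d'}J_{\{4,5\}}.\]
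The sum in the statement is then $\Psi(\lambda)-m_3m_4$. This suffices, because $c-a=2m_5-m_3\ge m_3+2m_4$, and so Lemma \ref{quad}(2) gives
\[ 12(\Psi(\lambda)-\Xi(\lambda))\ge3a^2+3c^2\ge\tfrac32(c-a)^2\ge12m_3m_4.\]

Now suppose that $m_5<\mu$. Define two functions of integral $1$ by
\[ (f,g):=\Big(\frac{\chi_{m_2+\mu}}{m_2+\mu},\frac{\chi_{m_5+\mu}}{m_5+\mu}\Big)\ \text{ if }m_2\le\mu,\qquad (f,g):=\Big(\frac{\chi_{m_2+\mu}-\chi_\mu}{m_2},\frac{\chi_\mu}{\mu}\Big)\ \text{ if }m_2>\mu,\]
and take
\begin{align*} \pi:={}&fJ_{\{2\},\{3,4\}}+gJ_{\{5\},\{3,4\}}+\frac{\chi_{m_1+m_2+\mu}-\mu f}{m_1+m_2}J_{\{1,2\}}\\
&+\frac{\chi_{m_2+m_5+\mu}-m_2f-m_5g}{\mu}J_{\{3,4\}}+\frac{\chi_{m_5+\mu}-\mu g}{m_5}J_{\{5\}}.\end{align*}
We have $\mu f\le1$ and $\mu g\le1$. Also $m_2f+m_5g\le1$: in the first case each summand is at most $\frac12$, and in the second their supports are disjoint. So all five coefficients are non-negative, and each has integral $1$. The row sums have the required form, and the sum in the statement is $\Psi(\lambda)\ge\Xi(\lambda)$. \end{proof}

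The use of leading entries in the next proof follows Meshulam's argument \cite{Me} for spaces of matrices of bounded rank.

\begin{Proposition}\label{sat} If $x\in\fu$ is saturated of type $\lambda$, then $\codim_\fc C_\fu(x)\ge\Xi(\lambda)-n^{3/2}$. \end{Proposition}

\begin{proof} Number the blocks as in Lemma \ref{bal}. An $(m\times m)$-matrix $Y$ over $\FF_q[t]$ \emph{represents} $y\in\fc$ if $yv_j=\sum_iY_{ij}(x)v_i$ for all $j$. In that case $V/yV$ is a quotient of the cokernel of $Y$ over $\FF_q[[t]]$, so that
\begin{equation}\label{det} \dim\ker y\le\ord_t\det Y.\end{equation}
Let $\widetilde W$ be the space of all matrices that represent elements of $C_\fu(x)$. It contains $t\cdot\mathrm{id}$ and all $t^{\ell_i}E_{ij}$. Order the positions column by column, each column from top to bottom. Let $w_{ij}$ be the least value of $\ord_tY_{ij}$ among those $Y\in\widetilde W$ that vanish at all positions after $(i,j)$. Then $w_{ij}\le\ell_i$ and $\gamma_{ij}:=w_{ij}-\max(\ell_i-\ell_j,0)\ge0$. Filtering $\fc$ by positions gives
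\[ \codim_\fc C_\fu(x)\ge\sum_{i,j}\gamma_{ij}.\]

We claim that, for every $r\le m$ and every permutation $\theta$ of $\{1,\ldots,r\}$,
\begin{equation}\label{perm} \sum_{j=1}^r(w_{\theta(j),j}-1)\ge-\sqrt n.\end{equation}
Choose $Y^{(j)}\in\widetilde W$ realizing $w_{\theta(j),j}$, and put $w:=\sum_jw_{\theta(j),j}$. The columns of $Y^{(j)}$ after the $j$-th vanish. Hence
\[ \det\Big(t\cdot\mathrm{id}+\sum_{j=1}^rz_jY^{(j)}\Big)=t^{m-r}F(t,z_1,\ldots,z_r),\]
where $F$ is the leading $(r\times r)$-minor, of degree at most $r$ in the $z_j$. The $j$-th column involves only $z_j,\ldots,z_r$. So the coefficient of $z_1\cdots z_r$ in $F$ is the $(r\times r)$-determinant whose $j$-th column is taken from $Y^{(j)}$. This determinant is triangular up to the order of its columns, and it has order $w$ in $t$.

The coefficient of $t^w$ in $F$ is therefore a polynomial of degree $r$ in which $z_1\cdots z_r$ occurs. Its alternating sum over $\{0,1\}^r$ is, up to sign, the coefficient of that monomial. So it is nonzero at some point of $\{0,1\}^r$. By \eqref{det}, this point gives $y\in C_\fu(x)$ with $\dim\ker y\le m-r+w$. As $x$ is saturated and $\dim\ker x=m$, we obtain \eqref{perm}.

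By Birkhoff's theorem, \eqref{perm} implies $\sum_{i,j}p_{ij}(w_{ij}-1)\ge-\sqrt n$ for every doubly stochastic matrix $p$ on $\{1,\ldots,r\}$. The same holds for balanced matrices. Indeed, these become doubly stochastic on increasing diagonal entries with $\ell_i=1$, and there $w_{ii}-1\le0$. Integration yields $\sum_{i,j}\Pi_{ij}(w_{ij}-1)\ge-n^{3/2}$. Since $\Pi$ is symmetric, we conclude that
\[ \sum_{i,j}\gamma_{ij}\ge\sum_{i,j}\Pi_{ij}\gamma_{ij}=\sum_{i,j}\Pi_{ij}\big(w_{ij}-\tfrac12|\ell_i-\ell_j|\big)\ge\Xi(\lambda)-n^{3/2}.\qedhere\]
\end{proof}

\subsection{Proof of Theorem C}
\begin{proof} Let $N$ be the number of commuting pairs in $\fu$. As $U_n(q)=1+\fu$, Burnside's lemma gives $\kk(U_n(q))=Nq^{-\binom n2}$. Note that $\lfloor7n^2/12\rfloor-\binom n2=\nu(n)$.

(1) A nilradical $\fn\subseteq\fu$ contains at least $q^{D(\fn)}$ commuting pairs, so the lower bound follows from Proposition \ref{class}.

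For the upper bound, let $N_0$ count the commuting pairs $(x,y)$ with $x$ saturated. The number of $x\in\fu$ of type $\lambda$ is at most $f^\lambda q^{(n^2-\dim\fc)/2}$, where $f^\lambda$ is the number of standard tableaux of shape $\lambda$, see \cite[\S2.3]{So}. We have $\sum_\lambda f^\lambda\le n!$ and $\frac12\dim\fc-\Xi(\lambda)=n^2/12$. Proposition \ref{sat} thus gives
\[ N_0\le n!\,q^{7n^2/12+n^{3/2}}.\]

For real $s$, let $N(s)$ count the commuting pairs with $\dim\ker x\le s$. Suppose that $x$ is not saturated and $\dim\ker x\le s$. Then some $y\in C_\fu(x)$ has $\dim\ker y\le s-\sqrt n$, and this is witnessed by a nonzero minor. A polynomial of degree at most $n$ that does not vanish identically on an $\FF_q$-space is nonzero on a proportion at least $q^{-n}$ of its points, by the minimum distance of Reed--Muller codes. So at least this proportion of the $y\in C_\fu(x)$ satisfy $\dim\ker y\le s-\sqrt n$. Interchanging $x$ and $y$, we find
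\[ N(s)\le N_0+q^nN(s-\sqrt n).\]
Since $N(s)=0$ for $s\le0$, it follows that
\[ N=N(n)\le N_0\sum_{0\le j<\sqrt n}q^{nj}\le2q^{n^{3/2}}N_0,\]
which is the asserted bound.

(2) By Theorem B, the commuting variety over $\overline{\FF}_q$ has $n/\gcd(n,6)$ components of maximal dimension. Each is determined by its projection $\fn_h$, and so is defined over $\FF_q$. The assertion now follows from the Lang--Weil estimate \cite{LW}. Its constant depends only on $n$, because the variety is defined by at most $\binom n2$ quadrics in $2\binom n2$ variables. \end{proof}

\end{document}
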